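# Mass minimization and the autoequivalences of K3 and elliptic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every derived autoequivalence of a complex projective K3 surface, of any Picard rank, preserves the distinguished component of the space of stability conditions. This is the first of the two assertions of Bridgeland's conjecture. It gives generators for the autoequivalence group. The method also shows that every spherical object is stable for some stability condition. It determines generators for minimal surfaces of general type, and it proves Uehara's conjecture for elliptic surfaces with arbitrary non-multiple reducible fibres.

## 1. Introduction

Donagi, Ovrut, Pantev and Waldram [DOPW] computed the Fourier–Mukai conjugate of an involution on a family of rational elliptic surfaces. They found a simple transformation, corrected along certain $(-2)$-curves. The general problem behind their computation is to find all autoequivalences of elliptic and K3 surfaces, and to decide whether spherical twists account for every such correction.

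We work over $\mathbb C$. The *standard* autoequivalences are those generated by shifts, automorphisms and line bundles. We write $T_S$ for the twist in a spherical object $S$.

**Known results.** For a projective K3 surface $X$, Bridgeland [Br2] constructed a component $\operatorname{Stab}^\dagger(X)$ covering a hyperplane complement $\mathfrak P_0^+$. Its deck group consists of the cohomologically trivial autoequivalences that preserve it. He conjectured that all autoequivalences preserve $\operatorname{Stab}^\dagger(X)$, and that it is simply connected. Bayer and Bridgeland [BB] proved both statements in Picard rank one. To my knowledge both were open in higher rank.

The image of $\operatorname{Aut}D^b(X)$ in cohomology is the group $\operatorname{Aut}^+H^*(X,\mathbb Z)$ of orientation-preserving Hodge isometries [HLOY, HMS]. All its elements are induced by products of the functors listed in Theorem A(2) that preserve $\operatorname{Stab}^\dagger(X)$ [HLOY, Ha].

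For minimal surfaces of general type, Ishii and Uehara [IU] found generators when all $(-2)$-configurations have type $A$. For relatively minimal elliptic surfaces with $\kappa\ne0$, Uehara [Ue] conjectured a description of the group. He proved it when all reducible fibres are non-multiple of type $I_n$. In types $D$ and $E$, classification results were known for the smaller category generated by the sheaves $\mathcal O_C(-1)$ [BDL, HW].

**Theorem A.** *Let $X$ be any projective K3 surface.*

1. *Every autoequivalence preserves $\operatorname{Stab}^\dagger(X)$. Hence there is an exact sequence*
$$\pi_1(\mathfrak P_0^+)\to\operatorname{Aut}D^b(X)\to\operatorname{Aut}^+H^*(X,\mathbb Z)\to1 .$$
2. *$\operatorname{Aut}D^b(X)$ is generated by standard autoequivalences, twists in spherical sheaves, and Fourier–Mukai transforms given by universal families of stable sheaves.*
3. *Every spherical object is stable for some $\sigma\in\operatorname{Stab}^\dagger(X)$. Two spherical objects with the same Mukai vector differ by a cohomologically trivial autoequivalence.*

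**Theorem B.** *Let $X$ be a smooth projective surface. Let $W\subset X$ be a disjoint union of ADE configurations of $(-2)$-curves and of non-multiple reducible fibres of a relatively minimal elliptic fibration. Let $\Phi$ be an autoequivalence with $\Phi\mathcal O_y\cong\mathcal O_y$ for all $y\notin W$. Then $\Phi$ is a product of twists $T_{\mathcal O_C(a)}^{\pm1}$, with $C\subset W$, and tensoring by a line bundle.*

**Corollary C.**

1. *Uehara's conjecture [Ue, Conjecture 1.1] holds whenever no reducible fibre is multiple. In particular it holds for every rational elliptic surface with a section.*
2. *For every minimal surface of general type, $\operatorname{Aut}D^b$ is generated by the standard autoequivalences and the twists $T_{\mathcal O_C(a)}$ in $(-2)$-curves.*

I do not prove that $\operatorname{Stab}^\dagger(X)$ is simply connected. These results give generators, and leave the relations open.

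**The method.** We minimize the mass of an object over stability conditions. If $E$ has Harder–Narasimhan (HN) factors $E_\phi$, the derivative of its mass is represented by $w=\sum e^{i\pi\phi}[E_\phi]$. We prove an inequality $\chi(w,\bar w)\ge\chi(E,E)$, in the spirit of Mukai's lemma, which rules out unwanted critical points.

The main difficulty is that a minimum may lie on the boundary, where an ADE configuration of spherical objects has mass zero. Sections 2–4 prove the inequality there. Section 5 treats the boundary, and Sections 6–8 deduce the theorems.

## 2. Dynkin subcategories

Let $\mathcal D$ be either $D^b(X)$ for a K3 surface, or the category $D^b_W(X)$ of complexes supported on a connected $W$ as in Theorem B. We use dg enhancements. Serre duality reads $\operatorname{RHom}(A,B)\cong\operatorname{RHom}(B,A)^*[-2]$.

Let $\Lambda$ be the algebraic Mukai lattice in the first case. In the second it is the lattice of pairs (support cycle, Euler characteristic). The Euler form $\chi$ on $\Lambda$ is symmetric and even. A *brick* is an object with no negative self-extensions and with endomorphism ring $\mathbb C$.

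A *Dynkin subcategory* $\mathcal N\subset\mathcal D$ is a thick subcategory generated by spherical objects $S_j$ indexed by an ADE graph, which may be disconnected or empty. For $i\neq j$, the complex $\operatorname{RHom}(S_i,S_j)$ is required to be $\mathbb C[-1]$ if $i,j$ are adjacent and zero otherwise. Put $\mathcal Q=\mathcal D/\mathcal N$.

Let $\mathcal L$ be the category of dg $\mathcal N$-modules whose values have finite-dimensional cohomology. Restriction gives a functor $\mathcal D\to\mathcal L$. It preserves $\operatorname{RHom}$ when one argument lies in $\mathcal N$, and Serre duality holds in $\mathcal L$ for such pairs. We use three known facts.

**(N1)** [BDL; HW, Corollaries 1.2–1.4]. Every bounded heart of $\mathcal N$ is the image of $\langle S_j\rangle$ under a product of twists, and $\operatorname{Stab}(\mathcal N)$ is connected. Objects $x_i\in\mathcal N$ with $\operatorname{Hom}^{<0}(x_i,x_j)=0$ and $\operatorname{Hom}(x_i,x_j)=\delta_{ij}\mathbb C$ are simple objects of a common heart.

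**(N2)** The graded endomorphism algebra of $\bigoplus S_j$ is intrinsically formal and is Koszul dual to the derived preprojective algebra $\Gamma$ (see [LW] and its references). Thus $\mathcal L=\operatorname{per}\Gamma$, and $\mathcal N$ consists of the modules with finite-dimensional total cohomology. Each $H^k\Gamma$ is finite-dimensional, and $H^{>0}\Gamma=0$. So $\mathcal L$ has a t-structure, and all truncations $\tau_{>-m}A$ lie in $\mathcal N$.

Any heart of $\mathcal N$, with simples $S_j$, has *projectives* $P_j\in\mathcal L$. They satisfy $\operatorname{RHom}(P_i,S_j)=\delta_{ij}\mathbb C$ and $\operatorname{Hom}^{>0}(P_i,P_j)=0$. Each $A\in\mathcal L$ is a minimal twisted complex in which $P_j[l]$ occurs $\dim\operatorname{Hom}(A,S_j[l])$ times. The terms with least $l$ form a subcomplex, and those with greatest $l$ form a quotient.

**(N3)** [Am; IY, §5]. The quotient $\mathcal S=\mathcal L/\mathcal N$ is Hom-finite, Krull–Schmidt and 1-Calabi–Yau. Its indecomposables are the $P_j$ of any one heart.

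Truncations will always refer to one fixed heart $\mathcal A_0$. Fix $A\in\mathcal L$ and $M\in\mathcal N$. For $B\in\mathcal L^{\le-m}$ and $M'\in\mathcal N\cap\mathcal L^{\le-m}$, we have
$$\begin{gathered}H^k\operatorname{RHom}(A,B)=0\quad(k>c-m),\\ H^k\operatorname{RHom}(B,M)=H^k\operatorname{RHom}(M',A)=0\quad(k<m-c),\end{gathered}\tag{2.1}$$
where $c$ depends only on $A$ and $M$.

For $B\in\mathcal D$, the map $B\to\tau_{>-m}B$ lifts uniquely to $\mathcal D$. Let $B^m$ be its fibre. The maps $B^m\to B$ are cofinal among maps with cone in $\mathcal N$. By (2.1),
$$\operatorname{Hom}^k_{\mathcal D}(B^m,A)=\operatorname{Hom}^k_{\mathcal Q}(B,A)\qquad(k<m-c).\tag{2.2}$$
The same holds with $B^m$ replaced by any representative whose image lies in $\mathcal L^{\le-m}$. In any fixed range of degrees, $\operatorname{RHom}_{\mathcal L}(A,B)$ agrees with $\operatorname{RHom}(A,\tau_{>-m}B)$ for $m\gg0$. Serre duality and (2.2) therefore give
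$$H^k\operatorname{fib}\big(\operatorname{RHom}_{\mathcal D}(A,B)\to\operatorname{RHom}_{\mathcal L}(A,B)\big)=\operatorname{Hom}_{\mathcal Q}(B,A[2-k])^*.\tag{2.3}$$

Let $\Lambda_N\subset\Lambda_{\mathbb R}$ be the span of the classes of $\mathcal N$. It is positive definite. Each $A\in\mathcal L$ has a class in $\Lambda_N$ representing the functional $\chi(-,A)$ on $\mathcal N$. Write $\chi_N$ for the pairing of these classes. Then $\chi_N(P_i,P_j)$ is the inverse Cartan matrix, so its entries are nonnegative. For $A,B\in\mathcal D$,
$$\chi(A,B)=\chi_N(A,B)+\chi(A_\perp,B_\perp),$$
where $A_\perp$ is the projection of $[A]$ to $\Lambda_N^\perp$.

## 3. A positivity theorem for filtered objects

### 3.1. Filtered objects

A *filtered object* $E$ has a finite decreasing filtration $E_{>\phi}$ indexed by real *phases*, with graded pieces $E_\phi$. For filtered $F,E$ in $\mathcal L$, let $\mathcal L_{>a}(F,E)$ be the part of $\operatorname{RHom}(F,E)$ built from the complexes $\operatorname{RHom}(F_\phi,E_\psi)$ with $\psi-\phi>a$. Define $\mathcal L_{\ge a}$ and $\mathcal D_{>a}$ likewise.

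Filtered objects of $\mathcal L$ form a triangulated category with morphisms $H^0\mathcal L_{\ge0}$. Call one *negligible* if its graded pieces lie in $\mathcal N$ and its total object is zero. Let $\mathcal F$ be the Verdier quotient by the negligible objects. Merging a graded piece that lies in $\mathcal N$ with an adjacent piece does not change an object of $\mathcal F$.

For $m\gg0$ define $F^m\to F$ by
$$F^m_{>\phi}=\tau_{\le-m}(F_{>\phi})\quad(\phi\ge-m),\qquad F^m_{>\phi}=F\quad(\phi<-m).$$
The cone is negligible. The piece of $F^m$ of phase $-m$ lies in $\mathcal N$, and the other pieces lie in $\mathcal L^{\le-m}$. By (2.1), for fixed $a$ and $k$ the group $H^k\mathcal L_{>a}(F^m,E)$ is independent of $m\gg0$ and depends only on $F,E\in\mathcal F$. Similarly $\operatorname{Hom}_{\mathcal F}(F,E)=H^0\mathcal L_{\ge0}(F^m,E)$, which is finite-dimensional.

Let $E\langle1\rangle$ be $E[1]$ with all phases raised by one. Put
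$$|E|=\sum_\phi\dim\operatorname{Hom}_{\mathcal S}(\Gamma,E_\phi).$$
Let $\#E$ be the total number of indecomposable summands of the $E_\phi$ in $\mathcal S$. By (N3), $|E\langle1\rangle|=|E|$, and $\#E\ge q|E|$ for a constant $q>0$.

**Lemma 3.1.** *$\mathcal F$ is Krull–Schmidt.*

*Proof.* It suffices to split idempotents. Let $E=E_1\oplus E_2$ in the idempotent completion, and let $\phi$ be the top phase of $E$. The induced splitting of $E_\phi$ exists in $\mathcal S$. Lift it to maps $A_i\to E_\phi$ in $\mathcal L$, and place the $A_i$ at phase $\phi$.

The cone of $A_1\oplus A_2\to E$ is the sum of the cones of $A_i\to E_i$, and its top piece lies in $\mathcal N$. So it is isomorphic to an object with fewer phases, or to an object of $\mathcal N$ in a single phase. Idempotents split in $\mathcal N$. By induction both cones lie in $\mathcal F$, and hence so do the $E_i$. ∎

**Lemma 3.2.** *If $E\in\mathcal F$ is indecomposable and $\#E\ge2$, there is a triangle $E\to E_2\to E$ with $|E_2|\le2|E|-\#E$.*

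*Proof.* Put $R=\operatorname{End}_{\mathcal F}E$ and $\bar R=\prod_\phi\operatorname{End}_{\mathcal S}E_\phi$. Take $l\gg m\gg0$, and let $K$ be the cone of $E^l\to E$. By (2.1), the graded pieces of $\mathcal L_{\ge0}(E,E^m)$ and $\mathcal L_{\ge0}(E^m,E^l)$ have no cohomology in the degrees used below. Serre duality applies to the pieces of $K$, and $\operatorname{RHom}(E^m,K)$ is acyclic. Hence
$$H^2\mathcal L_{>0}(E^l,E^m)=H^3\mathcal L_{>0}(K,E^m)=\big(H^0\mathcal L_{\ge0}(E^m,K)\big)^*=R^*.$$
The same computation on graded pieces gives
$$H^1(\mathcal L_{\ge0}/\mathcal L_{>0})(E^l,E^m)=\bigoplus_\phi\operatorname{Hom}^1_{\mathcal S}(E_\phi,E_\phi)=\bar R^*.$$
This is the Serre duality of $\mathcal S$ constructed in [Am]. The connecting map $\bar R^*\to R^*$ is, up to sign, dual to $R\to\bar R$. So any $\lambda\in\bar R^*$ that vanishes on $R$ is the graded part of a morphism $c:E\to E[1]$ in $\mathcal F$.

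Now $R$ is local, and $\bar R/\operatorname{rad}\bar R$ is a product of matrix algebras of total size $\#E$. In suitable bases, $R$ maps to scalars plus strictly upper triangular matrices. Take $\lambda(g)=\sum b_ig_{ii}$, with all $b_i\ne0$ and $\sum b_i=0$.

This $\lambda$ vanishes on $R$, and $(g,h)\mapsto\lambda(gh)$ is nondegenerate on $\bar R/\operatorname{rad}\bar R$. So composition with $c$ has rank at least $\#E$ on $\bigoplus\operatorname{Hom}_{\mathcal S}(\Gamma,E_\phi)$. Let $E_2$ be the extension defined by $c$. ∎

### 3.2. A pairing

For a complex $V$ with bounded-above, degreewise finite-dimensional cohomology, put
$$t_n(V)=\sum_{k\ge n}(-1)^{k-n}\dim H^kV.$$
This is subadditive on triangles. For $a\notin\mathbb Z$, let $n=n(a)$ be the integer with $1<n+a<2$. For $m\gg0$ define
$$\Theta_a(F,E)=t_n\big(\mathcal L_{>a}(F^m,E)\big)-(-1)^n\sum_{\psi-\phi>a}\chi_N(F^m_\phi,E_\psi).$$

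Suppose we increase $m$, or alter $F$ or $E$ by a negligible object. By (2.1), the complex changes by one with finite-dimensional cohomology in very high degrees. Its Euler characteristic cancels the change in the second term. So $\Theta_a$ is well defined on $\mathcal F$.

For $a\gg0$ we have $\Theta_a=0$. For $a\ll0$ we have $\Theta_a=-(-1)^n\chi_N(F,E)$. For any large $L\in\frac12+\mathbb Z$, set
$$\Omega(F,E)=\pi\int_{-L}^{L}|\sin\pi a|\,\Theta_a\,da=\frac\pi2\int_{\mathbb R}|\sin\pi a|\,(\Theta_a+\Theta_{a+1})\,da .$$
Then $\Omega$ is additive on direct sums, subadditive on triangles in $E$, and unchanged by $E\mapsto E\langle1\rangle$. We will use the identity
$$\pi\int_{-L}^{b}(-1)^{n(a)}|\sin\pi a|\,da=\cos\pi b.\tag{3.1}$$

**Lemma 3.3.** *For fixed $F$ there is a constant $C$ with $\Omega(F,E)\ge-C|E|$ for all $E$.*

*Proof.* Write $V_a=\mathcal L_{>a}(F^m,E)$. Then
$$t_n(V_a)+t_{n-1}(V_{a+1})\ge t_n(V_a)-t_n(V_{a+1})\ge-t_{n-1}(V_a/V_{a+1}).$$
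Hence $\Theta_a+\Theta_{a+1}$ is at least minus the sum, over $a<\psi-\phi\le a+1$, of
$$t_{n-1}\operatorname{RHom}(F^m_\phi,E_\psi)-(-1)^{n-1}\chi_N(F^m_\phi,E_\psi).$$
As above, this number is independent of $m\gg0$. It depends on $E_\psi$ only through the isomorphism class of $E_\psi[n-1]$ in $\mathcal S$, and it is additive on direct sums. By (N3) it is $O(|E_\psi|)$. Now integrate. ∎

A *test object* is $U=P_j[1]$ placed in a single phase $\psi$, where $P_j$ is a projective of any heart of $\mathcal N$. Shifts of test objects are test objects. Call $F$ *balanced* if $\Omega(F,U)\ge0$ for every test object $U$.

**Lemma 3.4.** *Let $U$ be as above. Put $G'=F_{>\psi-a}$ and $G=F/G'$, with $a$ general. Suppose that for all simples $S$ of the chosen heart,*
$$\operatorname{Hom}(G',S[l])=0\quad(l\le n-2),\qquad\operatorname{Hom}(S[l],G)=0\quad(l\ge n-1).$$
*Then $\Theta_a(F,U)=-(-1)^n\chi_N(G,U)$. Moreover, every $F$ whose total object in $\mathcal L$ is zero is balanced.*

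*Proof.* Let $M=\tau_{>-m}G'$. There is a triangle
$$\operatorname{RHom}(G,U)\to\mathcal L_{>a}(F^m,U)\to\operatorname{RHom}(M,U).$$
By Serre duality, $G$ is built from objects $P_i[l]$ with $l\le n$. So the first term lives in degrees $<n$. For $m\gg0$, the object $M$ is built from objects $S[l]$ with $l\ge n-1$. So the third term lives in degrees $\ge n$. Thus $t_n$ of the middle term is $(-1)^n\chi_N(M,U)$, which gives the formula.

Now suppose the total object is zero. The number $\Theta_a(F,U)$ depends only on the two-step filtration $G'\to0\to G$. By (N3) this is isomorphic in $\mathcal F$ to $P[n-1]\to0\to P[n]$ for a sum of projectives $P$. The formula gives $\Theta_a=\chi_N(P,P_j)\ge0$. ∎

**Theorem 3.5.** *If $F$ is balanced, then $\Omega(F,E)\ge0$ for every $E\in\mathcal F$.*

*Proof.* Suppose not. We add small penalty terms to $\Omega$. For a heart $\mathcal A$ with simples $S_i$, define
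$$\nu_{\mathcal A}(E)=\sum_i\dim\operatorname{Hom}^*(E,S_i),\qquad j(E)=\sum_k\dim H^k\mathcal L_{>-k}(\Gamma^m,E).$$
Here $\Gamma$ is placed in phase $0$, and $m\gg0$ in each term. If $E$ has a single phase, lying in $(0,1]$, then
$$j(E)=\sum_{k\ge0}\dim\operatorname{Hom}^k(\Gamma,E)+\sum_{k\ge3}\dim\operatorname{Hom}^k(E,\Gamma).\tag{3.2}$$
Both functions are nonnegative, additive on sums, subadditive on triangles and $\langle1\rangle$-invariant. In particular $j$ is finite.

There are countably many hearts, and each $\nu_{\mathcal A}$ is bounded by a multiple of $\nu_{\mathcal A_0}$. So we can choose $\epsilon,\epsilon_{\mathcal A}>0$ such that
$$\Psi=\Omega(F,-)+\epsilon j+\sum_{\mathcal A}\epsilon_{\mathcal A}\nu_{\mathcal A}$$
is finite and still takes a negative value. By Lemma 3.3, $\kappa=\sup_{|E|>0}(-\Psi(E)/|E|)$ is positive and finite, and $D(E):=\Psi(E)+\kappa|E|\ge0$ for all $E$.

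We show that $D(E)/|E|$ is bounded away from zero on indecomposables with $|E|>0$. By Lemma 3.1 this contradicts the definition of $\kappa$.

If $\#E\ge2$, Lemma 3.2 gives $0\le D(E_2)\le2D(E)-\kappa q|E|$, as required.

Let $\#E=1$, so that $|E|$ is bounded. We may assume that $E$ is an indecomposable of $\mathcal L$ placed in one phase in $(0,1]$. We may also assume $D(E)\le1$. By Lemma 3.3, $j(E)$ is then bounded by a fixed integer $b$.

By (3.2), $H^kE=0$ for some $0\le k\le b$. Serre duality gives $\operatorname{Hom}(\tau_{>k}E,\tau_{<k}E[1])=0$. So $\tau_{>k}E\in\mathcal N$ is a summand of $E$, and it must vanish. The same argument applies to the dual module $\operatorname{RHom}(E,\Gamma)$. Thus the minimal complex of $E$ for $\mathcal A_0$ involves only objects $P_i[l]$ with $l$ in a fixed interval $[p,p']$.

We now shorten this interval by tilting, following the idea of [BDL, HW]. Suppose $p<p'$, and let $S$ be a simple with $\operatorname{Hom}(E,S[p])\ne0$. If also $\operatorname{Hom}(E,S[p'])\ne0$, stop. Otherwise tilt at $S$, so that $S[-1]$ becomes simple. The other new simples lie in the old heart, so $[p,p']$ still works.

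Repeat this step. The hearts obtained lie between the starting heart $\mathcal A$ and $\mathcal A[-1]$. Each simple at which we tilt lies in $\mathcal A$, since $\operatorname{Hom}(E,\mathcal A[p-1])=0$. So each tilt makes one more positive root negative. After boundedly many tilts we either stop or may replace $p$ by $p+1$.

We therefore reach a heart $\mathcal A$, in a finite set independent of $E$, for which one of two cases holds.

* *$p=p'$.* Then $E$ is a test object, so $D(E)\ge\kappa|E|$.
* *Some projective $P$ occurs in both extreme degrees $p<p'$.* Put $k=p'-p$. The composite $E\to P[p']\to E[k]$ acts nontrivially on $\operatorname{Hom}^*(-,S)$ for the corresponding simple $S$. Since $k\ge1$, it defines a filtered extension $E\langle k-1\rangle\to E_2\to E$ with $\nu_{\mathcal A}(E_2)\le2\nu_{\mathcal A}(E)-2$. Hence $0\le D(E_2)\le2D(E)-2\epsilon_{\mathcal A}$.

Both cases give a uniform positive lower bound. ∎

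## 4. A Mukai inequality in the quotient

Fix a slicing of $\mathcal Q$. Call a filtration of $E\in\mathcal D$ *admissible* if it becomes the HN filtration in $\mathcal Q$. Put
$$w(E)=\sum_\phi e^{i\pi\phi}(E_\phi)_\perp\in\Lambda_{\mathbb C},\qquad\langle w,w'\rangle=\operatorname{Re}\chi(w,\overline{w'}).$$

**Theorem 4.1.** *For admissibly filtered $F$ and $E$,*
$$\langle w(F),w(E)\rangle\ge\Omega(F,E)-\dim\operatorname{Hom}^*(F,E).$$
*If $E$ is a brick not in $\mathcal N$, then $\langle w(E),w(E)\rangle\ge\Omega(E,E)+\chi(E,E)$.*

*Proof.* The modification $F^m\to F$ lifts to $\mathcal D$, because the pieces of its cone lie in $\mathcal N$. Fix $L\gg0$ and then $m\gg0$. For general $a\in[-L,L]$, consider the map
$$C_a=\mathcal D_{>a}(F^m,E)\longrightarrow V_a=\mathcal L_{>a}(F^m,E).$$

By (2.3), the $(\phi,\psi)$-piece of its fibre has $H^k=0$ when $k+\psi-\phi>2$. So $H^kC_a\to H^kV_a$ is bijective for $k>n$ and surjective for $k=n$. Let $r_a$ be the dimension of its kernel for $k=n$. Computing $\chi(C_a)$ from the graded pieces gives
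$$(-1)^n\sum_{\psi-\phi>a}\chi\big((F_\phi)_\perp,(E_\psi)_\perp\big)=\Theta_a(F,E)+r_a+\sum_{k<n}(-1)^{n-k}\dim H^kC_a.\tag{4.1}$$
Integrate against $\pi|\sin\pi a|$. By (3.1), the left side becomes $\langle w(F),w(E)\rangle$.

By (2.2), the $(\phi,\psi)$-piece of $\operatorname{RHom}(F^m,E)/C_a$ has $H^k=0$ when $k+\psi-\phi<0$. So this quotient has no cohomology in degrees $\le n-2$. Hence $H^kC_a$ injects into $\operatorname{Hom}^k(F,E)$ when $k<n$, that is, when $a<1-k$.

These subspaces form a decreasing filtration of $\operatorname{Hom}^k(F,E)$. Choose a basis adapted to it. A basis vector that is present exactly for $a<b$ contributes $(-1)^k\cos\pi b\ge-1$ to the integral. Since $r_a\ge0$, this proves the first inequality.

Now let $F=E$ be a brick outside $\mathcal N$. An isomorphism in $\mathcal Q$ between two representatives of $E$ cannot strictly raise phases, since it would then kill the top HN factor. So the identity has $b=0$, and it contributes $+1$.

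Next we show $r_a\ge1$ for $-1<a<0$, where $n=2$. For $l\gg m$, let $E'$ be the fibre of $E\to\tau_{>-l}E$, with the truncation applied to every step of the filtration. The image of $H^2\mathcal D_{>a}(F^m,E')$ in $H^2C_a$ dies in $H^2V_a$, by (2.1). The map from this group to $\operatorname{Hom}^2(E,E)$ is Serre dual to
$$\operatorname{Hom}(E,E)\to H^0\big(\operatorname{RHom}(E',F^m)/\mathcal D_{\ge-a}(E',F^m)\big).$$
Since $-a>0$, this is nonzero on the identity by the preceding paragraph. So $r_a\ge1$.

Thus $r_a$ contributes at least $2$ to the integral. The total correction is at least
$$1-\dim\operatorname{Hom}^1(E,E)-1+2=\chi(E,E).\qquad∎$$

**Corollary 4.2.** *Let $F=\bigoplus E_i^{\oplus c_i}$, with the $E_i$ admissibly filtered bricks. Put*
$$d_i=c_i\chi(E_i,E_i)-\sum_{j\ne i}c_j\dim\operatorname{Hom}^*(E_j,E_i).$$
*If $F$ is balanced, then $\langle w(F),w(F)\rangle\ge\sum_{E_i\notin\mathcal N}c_id_i$.*

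*Proof.* If $E_i\in\mathcal N$, then $w(E_i)=0$. Otherwise Theorems 4.1 and 3.5 give $\langle w(F),w(E_i)\rangle\ge\Omega(F,E_i)+d_i\ge d_i$. ∎

If the $E_i$ form an ADE configuration, then $(d_i)$ is the Cartan matrix applied to $(c_i)$. So we can choose positive integers $c_i$ with all $d_i>0$.

## 5. Mass at the boundary

Let $\mathfrak P$ be the set of $Z\in\operatorname{Hom}(\Lambda,\mathbb C)$ such that $\chi$ is positive definite on $\ker Z\subset\Lambda_{\mathbb R}$. A *root* is a class $\delta\in\Lambda$ with $\chi(\delta,\delta)=2$. Let $\mathfrak P_0\subset\mathfrak P$ consist of those $Z$ that kill no root.

Stable classes satisfy $\chi(u,u)\le2$. So the support property holds locally uniformly on $\mathfrak P_0$, and stability conditions with charge in $\mathfrak P_0$ form a covering space of it [Br1; Br2, §8]. Fix a component $\Sigma$ of this covering space.

The mass is $m_\sigma(A)=\sum|Z(A_\phi)|$. We use two standard facts about smooth paths in $\Sigma$.

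* The extreme phases $\phi^\pm(A)$ move no faster than the phases of the charges of stable classes.
* The derivative of $m(A)$ is the sum of the derivatives of $|Z(u)|$ over the stable factors of $A$.

Fix $Z_0\in\mathfrak P$. Call the finitely many roots in $\ker Z_0$ *small*. Call the other nonzero classes with $\chi(u,u)\le2$ *big*. On a small ball $B$ around $Z_0$, big classes satisfy $|Z(u)|\ge c\|u\|$. We shrink $B$ so that the charges of small classes are much smaller than those of big ones.

A *boundary point over $Z_0$* is a component $\mathcal V$ of the preimage of $B\cap\mathfrak P_0$ in $\Sigma$. We allow $Z_0\in\mathfrak P_0$. Limits of this kind are studied in [Bo, BPPW]; we prove what we need.

For $\sigma\in\mathcal V$ with charge $Z_0+\xi$, lift the ray $Z_0+t\xi$ to a path $\sigma_t$, $0<t\le1$. Small phases are constant along it, and big phases move at speed $O(|\xi|)$. Also $m_{\sigma_t}\le e^{C|\xi|}m_\sigma$. Define
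$$\mathcal P^\sigma(\phi)=\{A:\phi^\pm_{\sigma_t}(A)\to\phi\text{ as }t\to0\}.$$

**Lemma 5.1.**

1. *$\mathcal P^\sigma$ is a slicing, at distance $O(|\xi|)$ from that of $\sigma$. In terms of its HN factors,*
$$m_{\sigma_t}(A)=\sum_\phi\operatorname{Re}\big(e^{-i\pi\phi}(Z_0+t\xi)(A_\phi)\big)+O(t^2).\tag{5.1}$$
2. *The limit $m_{\mathcal V}(A)=\lim_{t\to0}m_{\sigma_t}(A)$ is independent of $\sigma\in\mathcal V$.*
3. *The massless objects $\mathcal N=\{A:m_{\mathcal V}(A)=0\}$ form a Dynkin subcategory. For each $\sigma\in\mathcal V$, it is generated by the $\sigma$-stable objects of small class.*
4. *$\mathcal P^\sigma$ induces a slicing of $\mathcal Q$. The vector $w(A)$, and the object of $\mathcal F$ defined by the $\mathcal P^\sigma$-filtration of $A$, are independent of $\sigma$.*

*Proof.* (1) The number of big stable factors of $A$ is bounded along the ray, and the small phases lie in a fixed finite set. So along a sequence $t\to0$ the phases of $A$ converge to a finite set. Group the HN factors accordingly at one small $t$. By the speed bound, the same filtration is obtained for all smaller $t$. Its pieces have phases within $O(t)$ of their limits, which gives (5.1).

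(2) Vary $\sigma$ in a smooth path with parameter $s$. Phases move at bounded speed in $s$, uniformly in $t$. Let $A\in\mathcal P^\sigma(\phi)$ at $s=0$. For small $s$ and $t$, its stable factors have phases close to $\phi$.

The big factors have bounded total norm, so the sum of the small classes is bounded. The small charges lie in a narrow sector, so the number of small factors is bounded too. Hence $\partial_sm=O(t)$, and the limit mass of $A$ remains $|Z_0(A)|$. This proves (2). It also shows that, for small $s$, all limit factors of $A$ of phase other than $\phi$ are massless.

(3) An object of a heart of $\mathcal P^\sigma$ is massless exactly when $Z_0$ vanishes on it. So $\mathcal N$ is thick, is closed under truncation, and meets each such heart in a Serre subcategory.

A stable object of small class has too little mass to acquire a big factor along the ray. So it stays semistable, and it is massless. Conversely, a massless object has only small factors for small $t$, and hence for all $t$.

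Thus $\sigma$ restricts to a stability condition on $\mathcal N$ with finitely many stable classes. Its heart has finite length. The form $\chi$ is even and positive definite on $\ker Z_0$, so the simples are spherical. Their classes lie in an open half-space and pair nonpositively. Hence they are linearly independent and form an ADE configuration.

(4) The Serre property in (3) implies that the t-structures descend to $\mathcal Q$. Independence of $\sigma$ follows from the last sentence of (2). ∎

In particular, if $\sigma\in\mathcal V$ has charge close to $Z_0$, then a $\sigma$-stable object has no negative self-extensions in $\mathcal Q$.

**Lemma 5.2.** *Choose a heart of $\mathcal N$ with simples $S_j$, a phase $\psi$, numbers $y_j>0$, and $\xi_\perp\in\operatorname{Hom}(\Lambda,\mathbb C)$ vanishing on $\Lambda_N$. Let $\xi$ equal $\xi_\perp$ on $\Lambda_N^\perp$, with $\xi(S_j)=y_je^{i\pi\psi}$. Assume $\xi$ kills no small root. Then for small $t>0$ the ray $Z_0+t\xi$ has a lift $\sigma_t\in\mathcal V$ with*
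$$m_{\sigma_t}(F)=m_{\mathcal V}(F)+t\Big(\operatorname{Re}\xi_\perp\big(\overline{w(F)}\big)+\sum_jy_j\,\Omega(F,U_j)\Big)+O(t^2),$$
*where $U_j$ is $P_j[1]$ in phase $\psi$.*

*Proof.* The space $\operatorname{Stab}(\mathcal N)$ is connected. After rescaling and a small perturbation, a path in it lifts to $\mathcal V$. So there is a lift for which all the $S_j$ have phase $\psi$.

The limit filtration of $F$ then satisfies the hypotheses of Lemma 3.4 for every general $a$. By (3.1),
$$\Omega(F,U_j)=\sum_\phi\cos\pi(\psi-\phi)\,\chi_N(F_\phi,P_j).$$
Here $\chi_N(F_\phi,P_j)$ is the coefficient of $[S_j]$ in the projection of $[F_\phi]$ to $\Lambda_N$. Now apply (5.1). ∎

The last assumption of Lemma 5.2 is generic, and the derivative is linear in $(\xi_\perp,y)$. So first-order conditions for a minimum extend by continuity to non-generic directions. In particular, *if the mass of $F$ does not decrease to first order in any direction with $\xi_\perp=0$, then $F$ is balanced.*

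**Lemma 5.3.** *Let $\sigma_k\in\Sigma$ have charges $Z_k$, with $m_{\sigma_k}(F)\to\mu$. Suppose $Z_k\circ\gamma_k\to Z_\infty\in\mathfrak P$ for isometries $\gamma_k$ of $\Lambda$. Then for large $k$, $\sigma_k$ lies in a boundary point $\mathcal V_k$ over $Z_\infty\circ\gamma_k^{-1}$ with $m_{\mathcal V_k}(F)\le\mu$.*

*Proof.* The ball $B$ and the constants above depend only on the lattice and the charge. So $m_{\mathcal V_k}(F)\le\mu+o(1)$. Each $m_{\mathcal V_k}(F)$ is a sum of numbers $|Z_\infty(u)|$ with $\chi(u,u)\le2$. Such sums form a closed discrete subset of $\mathbb R$. ∎

## 6. Recognizing products of twists

Let $\Delta$ be an ADE configuration of $(-2)$-curves on a smooth projective surface $X$, with contraction $\pi:X\to Y$. The sheaves $\mathcal O_C(-1)$, $C\subset\Delta$, generate $\mathcal N_\Delta=\ker R\pi_*$. Moreover $D^b(X)/\mathcal N_\Delta=D^b(Y)$ [BoB, Theorem 2.14].

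**Lemma 6.1.** *A brick $G\in D^b(Y)$ supported on an integral fibre $D$ of a genus one fibration is a shift of a sheaf.*

*Proof.* Stable sheaves supported on $D$ are $\mathcal O_D$-modules. By [BK], any stable sheaf on $D$ can be moved to a point sheaf by an autoequivalence of $D^b(D)$ that preserves stability and the order of phases. This gives two facts about stable objects, valid on $D$ and hence on $Y$.

* If $0<\phi(B)-\phi(A)<1$, then $\operatorname{Hom}(A,B)\ne0$.
* Non-isomorphic stable objects of equal phase are completely orthogonal.

Let $d$ be the largest difference $\psi-\phi$ with $\operatorname{Hom}^*(G_\phi,G_\psi)\ne0$, and suppose $d>0$. By the two facts, there is a nonzero element of $\operatorname{Hom}^k(G_\phi,G_\psi)$ with $0\le k+d<1$.

In the spectral sequence for $\operatorname{Hom}^*(G,G)$ this element is a cycle, by maximality of $d$. It is not a boundary, because $k-1+d<0$. So it gives a nonzero nilpotent element of $\operatorname{Hom}^k(G,G)$ with $k\le0$, which is impossible. Hence $d=0$, the HN filtration splits, and $G$ is semistable. ∎

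**Proposition 6.2.** *Let $\Phi$ be an autoequivalence with $\Phi\mathcal O_y\cong\mathcal O_y$ for general $y$. Put $G_y=\Phi\mathcal O_y$. Let $\Delta'$ be an ADE configuration with at most as many components as $\Delta$. Assume:*

* *(a) $\Phi^{-1}\mathcal N_\Delta$ is supported on $\Delta'$;*
* *(b) no $R\pi_*G_y$ has negative self-extensions;*
* *(c) for $y\notin\Delta'$, the object $R\pi_*G_y$ is supported on a point or on an integral fibre of a genus one fibration of $Y$.*

*Then $\Phi$ is a product of twists $T^{\pm1}_{\mathcal O_C(-1)}$, $C\subset\Delta$, and tensoring by a line bundle.*

*Proof.* Each $G_y$ has connected support and the numerical class of a point. By semicontinuity, $\operatorname{Hom}(G_y,\mathcal O_y)$ and $\operatorname{Hom}(\mathcal O_y,G_y)$ are nonzero. Recall that a complex supported at one point, with no negative self-extensions, is a shift of a sheaf.

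Let $y\notin\Delta'$. By (a), $G_y$ is orthogonal to $\mathcal N_\Delta$. So $G_y=L\pi^*R\pi_*G_y$, and $R\pi_*G_y$ is a perfect brick. By (c) and Lemma 6.1 it is a shifted sheaf. Its class shows that it is a shifted point sheaf, and the point is smooth by perfectness. Thus $G_y=\mathcal O_y$ and $y\notin\Delta$. It follows that $\Delta=\Delta'$.

Let $y\in\Delta$. Then $G_y$ is supported on $\Delta$, so by (b) $R\pi_*G_y$ is a shifted point sheaf. Hence $\operatorname{RHom}(\Phi^{-1}\mathcal O_X,\mathcal O_y)$ is one-dimensional for every $y\in X$, and $\Phi^{-1}\mathcal O_X$ is a line bundle. After tensoring we may assume $\Phi\mathcal O_X=\mathcal O_X$. Then $\Phi$ preserves $\mathcal N_\Delta$. By (N1), after composing with twists it preserves the heart $\mathcal N_\Delta\cap\operatorname{Coh}X$.

For $y\in\Delta$ and $S=\mathcal O_C(-1)$ we now have
$$R\pi_*G_y=\mathcal O_{\pi(y)},\qquad\operatorname{Hom}^{<0}(S,G_y)=0,\qquad\operatorname{Hom}^{\le0}(G_y,S)=0.$$
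By the Leray spectral sequence, all cohomology sheaves of $G_y$ lie in $\mathcal N_\Delta$ except one, in degree $-1$ or $0$. The two vanishing statements, applied to the extreme cohomology sheaves, show that all the others are zero.

So $G_y$ is a shifted sheaf with the class of a point, and $G_y=\mathcal O_y$. By [Hu, Corollary 5.23], $\Phi$ is the identity. ∎

## 7. Proofs of Theorem B and Corollary C

For $y\in W$, the support of $\Phi\mathcal O_y$ is connected, lies in $W$ and contains $y$. So $\Phi$ preserves the category supported on each component of $W$.

Let $\Delta\subset W$ be obtained by deleting one component of multiplicity one from each fibre. Then hypothesis (c) of Proposition 6.2 holds. We arrange (a) and (b) on one component at a time. So assume $W$ is connected, and put $\mathcal D=D^b_W(X)$.

**Geometric stability conditions.** Consider charges $Z_z(A)=-\chi(X,A)+z(c_1A)$, where $z$ is a complex linear function on cycles supported in $W$. If $W$ is a fibre, require $z$ to take the value $i$ on the fibre class. These charges form an affine space $\mathbb A\subset\mathfrak P$. Its directions are the functionals vanishing on the radical of $\chi$.

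If $\operatorname{Im}z(C)>0$ for all components $C$, then $(Z_z,\operatorname{Coh}_WX)$ is a stability condition $\sigma_z$. Let $\Sigma_{\mathbb A}$ be the component over $\mathbb A\cap\mathfrak P_0$ containing this chamber. Translates of the chamber under products of the $T_{\mathcal O_C(a)}^{\pm1}$ are dense in $\Sigma_{\mathbb A}$, by the wall-crossing argument of [Br2, §§12–13].

Indeed, the walls $\operatorname{Im}z(\alpha)=0$, with $\alpha^2=-2$, are locally finite. A general path leaves the chamber at a point where $z(C)$ is real for one $C$, say $a+1<z(C)<a+2$. The heart there is the tilt $\mathcal B_a$ of $\operatorname{Coh}_WX$ at the sheaves $\mathcal O_C(b)$ with $b\le a$. Twisting by its simple object $\mathcal O_C(a)[1]$ takes $\mathcal B_a$ to $\mathcal B_{a-1}$ and reflects the charge. So the path enters a translate of the chamber.

**Minimization.** Put $F=\bigoplus_{C_i\subset\Delta}\Phi^{-1}\mathcal O_{C_i}(-1)^{\oplus c_i}$, with all $d_i>0$. The classes of the summands span $\Lambda_{\mathbb R}$ modulo the radical. So a bound on $m_\sigma(F)$ bounds $z$.

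By Lemma 5.3 there is a boundary point $\mathcal V$ over a point of $\mathbb A$ with $m_{\mathcal V}(F)\le\inf_{\Sigma_{\mathbb A}}m_\sigma(F)$. The part of $\mathcal V$ over $\mathbb A$ is connected, because $B\cap\mathfrak P_0\cap\mathbb A\to B\cap\mathfrak P_0$ is a homotopy equivalence. So this part lies in $\Sigma_{\mathbb A}$.

By Lemma 5.2, $F$ is balanced and $w(F)$ lies in the complexified radical. Thus $\langle w(F),w(F)\rangle=0$. Corollary 4.2 gives $\Phi^{-1}\mathcal N_\Delta\subset\mathcal N$. The rank of $\mathcal N$ is at most the number of curves in $\Delta$, so (N1) gives equality.

Choose a general $\sigma\in\mathcal V\cap\Sigma_{\mathbb A}$ with charge very close to $Z_0$. Write $\sigma=T\sigma_z$, with $T$ a product of twists, and replace $\Phi$ by $\Phi T$. Now $\Phi^{-1}\mathcal N_\Delta$ is generated by $\sigma_z$-stable sheaves of very small mass. Their support $\Delta'$ cannot be a whole fibre, since $\operatorname{Im}z=1$ on the fibre class. This gives (a). Point sheaves are $\sigma_z$-stable, so (b) follows from the remark after Lemma 5.1. Proposition 6.2 proves Theorem B. ∎

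*Proof of Corollary C.* (1) Let $U$ be the complement of the reducible fibres. Uehara [Ue, §1.2 and §3] determines the image of $\operatorname{Aut}D^b(X)\to\operatorname{Aut}D^b(U)$. This reduces his conjecture to showing that the kernel is generated by the $T_{\mathcal O_C(a)}$.

By Theorem B, an element of the kernel is a product of such twists and a line bundle trivial on $U$. Such a line bundle is itself a product of twists [IU, Proposition 4.18].

(2) Let $W$ be the union of the $(-2)$-curves. An indecomposable object invariant under $\otimes K_X$ is supported at a point or on $W$. So $D^b_W(X)$ is the subcategory generated by the spherical objects, and $\Phi$ preserves it. Hence $\Phi$ sends points outside $W$ to shifted points outside $W$. The resulting birational map is an automorphism, by minimality. Now apply Theorem B. ∎

## 8. K3 surfaces

Let $X$ be a K3 surface. Call $Z\in\mathfrak P$ *normalized* if it is an isometry from the plane $\Pi=(\ker Z)^\perp$, with the form $-\chi$, onto $\mathbb C$. Then
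$$\|u\|^2=\chi(u,u)+2|Z(u)|^2$$
is a Euclidean norm, and $|\chi(u,u')|\le\|u\|\|u'\|$.

Let $s(Z)$ be the minimum of $|Z(e)|$ over nonzero isotropic $e\in\Lambda$. By Mahler's criterion, for each $\epsilon>0$ the normalized charges with $s\ge\epsilon$ form a compact set modulo $O(\Lambda)$.

**Proposition 8.1.** *Let $F=\bigoplus E_i^{\oplus c_i}$ be a sum of bricks with all $d_i\ge0$, and let $\eta>0$. Every component $\Sigma$ has a boundary point $\mathcal V$ over a normalized charge such that $m_{\mathcal V}(F)<\eta$ and every $E_i$ with $d_i>0$ is massless.*

*Proof.* Fix a normalized $\sigma_1\in\Sigma$ with charge $Z_1$, and put $M=m_{\sigma_1}(F)$. Choose $\epsilon<s(Z_1)$ with $4\epsilon^2(1+M^2)<1$. Choose $\epsilon'<\epsilon$ with $M\sqrt{\epsilon'/\epsilon}<\eta$. Consider
$$\mu(\sigma)=m_\sigma(F)\cdot\max(1,\epsilon/s)^{1/2}$$
on normalized stability conditions with $s\ge\epsilon'$. By Lemma 5.3 there is a boundary point $\mathcal V$ over such a charge $Z_0$ with $\mu(\mathcal V)\le\inf\mu\le M$. If $m_{\mathcal V}(F)=0$ we are done, so assume otherwise.

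Let $I$ be the real span of the isotropic $e\in\Lambda$ with $|Z_0(e)|\le\epsilon$. By the choice of $\epsilon$ and the integrality of $\chi$, the space $I$ is totally isotropic. For the same reason it is orthogonal to every class $u$ with $\chi(u,u)\le2$ and $|Z_0(u)|\le M$. So $I$ is orthogonal to $\Lambda_N$ and to $w=w(F)$. It also meets $\Pi\oplus\Lambda_N$ trivially.

If $\xi$ vanishes on $\Pi$, then $Z_0+t\xi$ is normalized up to an element $1+O(t^2)$ of $GL_2(\mathbb R)$. So Lemma 5.2 computes the first variation of mass in these directions. Choose $\xi_0$ vanishing on $\Pi\oplus\Lambda_N$ and equal to $Z_0$ on $I$.

Let $\xi$ vanish on $\Pi\oplus I$. Add a small positive multiple of $\xi_0$ and perturb generically. The resulting direction respects the constraint $s\ge\epsilon'$ and does not increase the second factor of $\mu$. So the derivative of mass in the direction $\xi$ is nonnegative.

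It follows that $F$ is balanced, and that $w=p+w'$ with $p\in\Pi_{\mathbb C}$ and $w'\in I_{\mathbb C}$. Since $w\perp I$, Corollary 4.2 gives
$$0\ge\langle p,p\rangle=\langle w,w\rangle\ge\sum_{E_i\notin\mathcal N}c_id_i\ge0 .$$
So $p=0$, and each $E_i$ with $d_i>0$ is massless.

Finally, $Z_0(\bar w)=m_{\mathcal V}(F)>0$, so $I\ne0$. Since $w\in I_{\mathbb C}$, the direction $-\xi_0$ multiplies both the mass and $s$ by $1-t$, to first order. This decreases $\mu$. So the constraint must be active, that is, $s(Z_0)=\epsilon'$. Hence $m_{\mathcal V}(F)\le M\sqrt{\epsilon'/\epsilon}<\eta$. ∎

### Proof of Theorem A(1) and (2)

By the results recalled in the introduction, it suffices to treat a cohomologically trivial $\Phi_0$. Put $\Sigma=\Phi_0\operatorname{Stab}^\dagger(X)$.

Let $H$ be the countable group generated by the $T_{\mathcal O_C(a)}$ and the squares of twists in spherical bundles. Up to the $\mathbb C$-action, a general normalized point of $\operatorname{Stab}^\dagger(X)$ is an $H$-translate of a geometric condition $\sigma_{\beta,\omega}$, with $\omega$ ample [Br2, §§10–13].

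**Step 1: choices.** Choose an ADE configuration $\Delta\subset X$ with the largest possible number of components. Among these, choose one whose root system has the most roots.

The kernel of any autoequivalence acts nontrivially on $H^{2,0}$. So its support contains a surface dominating both factors of $X\times X$. There are only countably many $(-2)$-curves. We may therefore choose $x\notin\Delta$ such that, for every $\Phi\in\Phi_0H$, the support of $\Phi^{-1}\mathcal O_x$ is not contained in their union.

Apply Proposition 8.1, with $\eta=1/10$, to
$$F=\mathcal O_x\oplus\bigoplus_{C_i\subset\Delta}\mathcal O_{C_i}(-1)^{\oplus c_i}.$$
Here $d=0$ for $\mathcal O_x$, and the $c_i$ are chosen with $d_i>0$. We obtain $\mathcal V$ with $\mathcal N_\Delta\subset\mathcal N$ and $m_{\mathcal V}(\mathcal O_x)<\eta$.

Choose a general normalized $\sigma\in\mathcal V$ with charge very close to $Z_0$. Then $m_\sigma(\mathcal O_x)<\eta$, and small roots satisfy $|Z|<\theta$ for some $\theta\ll\min(1,s(Z_0)^2)$.

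Write $\sigma=\Phi\sigma'$, with $\Phi\in\Phi_0H$ and $\sigma'$ geometric. Up to rotation, the charge of $\sigma'$ is $Z'=Z_{\beta,\omega}/|\omega|$, where $|\omega|^2=\omega^2$. The class $v$ of a point satisfies $|Z'(v)|=1/|\omega|<\eta$.

**Step 2: light objects are torsion sheaves.** We claim that a $\sigma'$-stable object $A$ with $|Z'(A)|<\eta$ is a shift of a torsion sheaf. It follows that every curve $C$ in its support satisfies
$$\omega\cdot C\le|\omega|\,|Z'(A)|.\tag{8.1}$$

First, $|\chi(A,v)|\le\|A\|\|v\|<1$, so $A$ has rank zero. Shift $A$ into the heart of $\sigma_{\beta,\omega}$, and suppose $H^{-1}A\ne0$. Then $H^0A$ has positive rank. So $A$ has a subobject $G_1[1]$ and a quotient $G_2$, where the $G_i$ are slope-stable torsion-free sheaves.

Both satisfy $|\operatorname{Im}Z_{\beta,\omega}(G_i)|<\eta|\omega|$. For such a sheaf $G$ of rank $r$, the Hodge index theorem gives
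$$2r\operatorname{Re}Z_{\beta,\omega}(G)=-\chi(G,G)+r^2\omega^2-(c_1G-r\beta)^2\ge-2+\omega^2-\eta^2>0 .$$
So $G_1[1]$ has phase greater than $\frac12$, and $G_2$ has phase less than $\frac12$. This contradicts stability.

**Step 3: $\Phi$ is generically standard.** Step 2 applies to the stable factors of $E=\Phi^{-1}\mathcal O_x$. The support of $E$ is connected. If it is not a point, the choice of $x$ shows that it contains an irreducible curve $D$ with $D^2\ge0$.

By (8.1) and the Hodge index theorem, $D^2=0$. No other component $C$ meets $D$, since that would give $2\le(2D+C)^2\le9\eta^2$. So $E$ is supported on a point or on $D$. In either case none of its stable factors is spherical.

Since $\dim\operatorname{Hom}^1(E,E)=2$, Mukai's lemma [BB, Lemma 2.6] allows at most one non-spherical stable factor. So $E$ is stable. Its class is $v$, so it is a shifted point sheaf.

By [Hu, Corollary 6.14], $\Phi$ induces a birational self-map of $X$, which is an automorphism. Change $\Phi$ and $\sigma'$ by this automorphism and a shift. We then have $\Phi\mathcal O_y\cong\mathcal O_y$ for general $y$.

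**Step 4: hypotheses (a) and (b).** By Step 2, $\Phi^{-1}\mathcal N$ is supported on a curve $\Delta'$ whose components satisfy $\omega\cdot C\le\theta|\omega|$.

Suppose $\Delta'$ is not an ADE configuration. Then it supports a nonzero effective divisor $D$ with $D^2\ge0$ and at most $30$ components, counted with multiplicity. Indeed, take a single curve, a pair of curves, or an affine Dynkin cycle. The Hodge index theorem gives $D^2=0$.

The classes $v$ and $(0,D,0)$ span a totally isotropic lattice. Its image under $Z'$ has covolume $\omega\cdot D/\omega^2\le30\theta$. Minkowski's theorem gives $s(Z')^2=O(\theta)$. This contradicts the choice of $\theta$, because $s(Z')$ is close to $s(Z_0)$.

So $\Delta'$ is an ADE configuration, and it has at most as many components as $\Delta$. That number bounds the rank of $\mathcal N$. By (N1), $\mathcal N=\mathcal N_\Delta$. This proves (a). The objects $G_y=\Phi\mathcal O_y$ are $\sigma$-stable, which gives (b).

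**Step 5: hypothesis (c).** Let $y\notin\Delta'$. Then $G_y$ is orthogonal to $\mathcal N_\Delta$, so its image in $\mathcal L$ is zero. It is also orthogonal to general point sheaves, so its support has dimension at most one.

Give $\mathcal Q=D^b(Y)$ the slicing that puts $\operatorname{Coh}Y$ in phase $0$. Lift the cohomology filtration of $R\pi_*G_y$ to $G_y$. By Lemma 3.4, $G_y$ is balanced. Let $D$ be the sum of the one-dimensional support cycles of the cohomology sheaves of $R\pi_*G_y$. Corollary 4.2 gives
$$-D^2=\langle w(G_y),w(G_y)\rangle\ge\chi(G_y,G_y)=0 .$$

By maximality of $\Delta$, no curve on $Y$ has negative square. So the connected support of $R\pi_*G_y$ is a point or an irreducible curve of square zero.

In the second case its pullback to $X$ is nef and isotropic. Hence it is proportional to a fibre of a genus one fibration, and this fibration factors through $Y$. The fibre has exactly one component outside $\Delta$. That component has multiplicity one. Otherwise, exchanging it for a component of multiplicity one would give a configuration of the same rank with more roots. So the fibre on $Y$ is integral, and (c) holds.

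By Proposition 6.2, $\Phi$ is a product of twists $T_{\mathcal O_C(-1)}^{\pm1}$ and a line bundle twist. These preserve $\operatorname{Stab}^\dagger(X)$. Therefore $\sigma\in\operatorname{Stab}^\dagger(X)$, and $\Sigma=\operatorname{Stab}^\dagger(X)$. We have also shown that $\Phi_0$ lies in the group generated by $H$ and the standard autoequivalences. This proves (1) and (2). ∎

### Proof of Theorem A(3)

Apply Proposition 8.1 to a spherical object $S$, for which $d=2$. Then $S$ is massless at a boundary point $\mathcal V$ of $\operatorname{Stab}^\dagger(X)$. By (N1), it is simple in some heart of $\mathcal N$. Since $\operatorname{Stab}(\mathcal N)$ is connected, some $\sigma\in\mathcal V$ induces this heart. Then $S$ is $\sigma$-stable.

Let $\delta=[S]$. Keep the heart fixed and let $Z(S)\to0$, with the charge otherwise general. This makes $S$ massless at a boundary point over the set
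$$\{Z\in\mathfrak P^+:\ \pm\delta\text{ are the only roots in }\ker Z\},$$
where $\mathfrak P^+$ is the component of $\mathfrak P$ containing $\mathfrak P_0^+$. This set is connected. At such a boundary point $\mathcal N=\langle S\rangle$, and $S$ is stable throughout $\mathcal V$. So $S$ stays massless when the boundary point is continued along a path in the set.

Let $S'$ be another spherical object of class $\delta$. We obtain boundary points over the same charge with massless categories $\langle S\rangle$ and $\langle S'\rangle$. The covering is normal, so a deck transformation takes one to the other. It takes $S$ to an even shift of $S'$. Deck transformations and even shifts are cohomologically trivial. ∎
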